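# The Lipschitz-free spaces over $c_0$, $\ell_p$ and $L_p$ are pairwise non-isomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Lipschitz-free spaces over $c_0$, $\ell_p$ and $L_p$, $1\le p<\infty$: two of them are isomorphic only if the underlying spaces are. This answers a question of Candido, Cúth and Doucha for every $p$. We also show that $\mathcal F(\ell_1)$ is weakly sequentially complete and has the Dunford–Pettis property, whereas $\mathcal F(L_1)$ is isomorphic to Pełczyński's universal basis space.

## 1. Introduction

All spaces are real, and $\simeq$ denotes linear isomorphism. The Lipschitz-free space $\mathcal F(X)$ is the closed span of the evaluations $\delta(x)$ in $\mathrm{Lip}_0(X)^*$. We ask when $\mathcal F(X)\simeq\mathcal F(Y)$.

### Previous results

Different spaces can have the same free space. Dutrieux and Ferenczi [DF] proved that $\mathcal F(C(K))\simeq\mathcal F(c_0)$ for every infinite compact metric space $K$. Candido, Cúth and Doucha proved that $\mathrm{Lip}_0(\ell_p)\simeq \mathrm{Lip}_0(L_p)$ for all $1\le p<\infty$, and asked [CCD, Question 6]:

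> Is $\mathcal F(\ell_p)\simeq\mathcal F(L_p)$ for every (some) $1\le p\ne2<\infty$?

Few ways of distinguishing such spaces are known; see the discussion in [S, §1].

* Godefroy and Kalton [GK] showed that $\mathcal F(X)$ has the bounded approximation property (BAP) if and only if $X$ does.
* The theorem of Kochanek and Pernecká [KP], together with the compact reduction of [ANPP], shows that $\mathcal F(X)$ is weakly sequentially complete for superreflexive $X$. This separates $\mathcal F(c_0)$ from $\mathcal F(\ell_p)$ and $\mathcal F(L_p)$ for $1<p<\infty$.
* Cúth and Kalenda [CK] recently proved that, for separable $X$, the space $\mathcal F(X)$ is complemented in its bidual exactly when $X$ is isomorphic to a Hilbert space. This separates $\mathcal F(\ell_2)$ from all the others.

To my knowledge, all remaining pairs of these classical spaces were undecided.

### New results

**Theorem A.** *Let $X,Y\in\{c_0\}\cup\{\ell_p,L_p:1\le p<\infty\}$. Then $\mathcal F(X)\simeq\mathcal F(Y)$ if and only if $X=Y$ or $\{X,Y\}=\{\ell_2,L_2\}$.*

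This follows from three structural theorems.

**Theorem B.** *The space $\mathcal F(X)$ is weakly sequentially complete if $X=\ell_1$ or $X$ is reflexive. Moreover, $\mathcal F(\ell_1)$ has the Dunford–Pettis property.*

**Theorem C.** *Let $X$ be separable with the BAP, and let $Z$ be a reflexive space isomorphic to a complemented subspace of $\mathcal F(X)$.*

1. *$Z^*$ has every Rademacher type and cotype that $X^*$ has.*
2. *If $X=\ell_p$, $1<p<\infty$, then every normalized weakly null sequence in $Z^*$ has a subsequence equivalent to the unit vector basis of $\ell_{p'}$, where $1/p+1/p'=1$.*

Let $\mathbb P$ be Pełczyński's universal basis space. It has a basis, and every separable space with the BAP is isomorphic to a complemented subspace of it [P1, P2].

**Theorem D.** *$\mathcal F(L_1)\simeq\mathbb P$.*

These theorems also settle three further questions.

* The space $c_0$ does not embed into $\mathcal F(\ell_1)$. This was asked in [CDW].
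* We have $\mathcal F(c_0)\not\simeq\mathbb P$. This answers the part of [CDW, Question 2] that concerns $\mathbb P$.
* The space $\mathcal F(L_1)$ contains every separable Banach space, although $c_0$ does not embed bi-Lipschitzly into $L_1$. (Such an embedding would give a linear copy of $c_0$ in the cotype 2 space $L_1^{**}$; see [BL, Chapter 7].) This answers negatively the question from [DF] of whether universality of $\mathcal F(X)$ forces a bi-Lipschitz copy of $c_0$ in $X$.

The Dunford–Pettis property of $\mathcal F(\mathbb R^n)$ was obtained recently in [DP].

### Method

The key idea is Bourgain's gluing argument [B], in the form used by Kochanek and Pernecká [KP]. Multiplying a Lipschitz function of tiny supremum norm by a cutoff almost multiplies its derivative by that cutoff. Cutoffs of the form $\prod_{j<n}(1-u_j)$ then produce weakly unconditionally Cauchy series.

In [KP], superreflexivity supplies the functions to be glued. Here we obtain them from the *failure of an inequality*. The result is a control-measure theorem valid in every Banach space (Section 3), from which Theorems B and C follow.

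Theorem D is a separate construction. It uses the description of free spaces by divergences [CKK], and rapidly oscillating layers of the kind familiar from compensated compactness.

## 2. Preliminaries

A Lipschitz map $f:X\to Z$ with $f(0)=0$ has a linearization $\hat f:\mathcal F(X)\to Z$ of norm $\operatorname{Lip}f$. If $f_j\to f$ pointwise with bounded Lipschitz constants, then $\hat f_j\to\hat f$ strongly. For $0\in K\subset X$, we regard $\mathcal F(K)$ as a subspace of $\mathcal F(X)$.

A set is *weakly precompact* if every sequence in it has a weakly Cauchy subsequence. Besides textbook facts, we use the following results.

* **(F1)** [GK, Theorems 3.1 and 5.3] A separable Banach space $X$ is isometric to a complemented subspace of $\mathcal F(X)$. If $X$ has the BAP, so does $\mathcal F(X)$.
* **(F2)** [ANPP, Theorem 2.3] If $W\subset\mathcal F(X)$ is weakly precompact and $\eta>0$, then $W\subset\mathcal F(K)+\eta B_{\mathcal F(X)}$ for some compact $K\subset X$.
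* **(F3)** [HJ, Corollary 8] Suppose $X$ is separable and has a Lipschitz $C^1$ bump function, as every separable reflexive space does. Then there is $C$ such that every real $1$-Lipschitz function on $X$ is a uniform limit of $C$-Lipschitz $C^1$ functions.
* **(F4)** [Ka, Theorem 3.1] For every Banach space $X$, $\mathcal F(X)\simeq\ell_1(\mathcal F(X))$.

**Local Lipschitz constants.** For a Lipschitz function $g:X\to\mathbb R$, put
$$\operatorname{lip}g(x)=\inf_{r>0}\operatorname{Lip}\big(g|_{B(x,r)}\big).$$
This function is upper semicontinuous, and it equals $\|Dg(x)\|$ if $g$ is $C^1$. Writing $\mathcal H_{[x,y]}$ for length measure on a segment, we have
$$|g(x)-g(y)|\le\int\operatorname{lip}g\,d\mathcal H_{[x,y]},\qquad 
\operatorname{lip}(\theta g)\le|\theta|\operatorname{lip}g+|g|\operatorname{Lip}\theta. \tag{1}$$
In particular, $\operatorname{Lip}g=\sup\operatorname{lip}g$.

**Smoothing.** Suppose that $P_j$ are finite-rank operators on $X$ with $\|P_j\|\le b$ and $P_j\to I$ strongly. Let $f:X\to Z$ be Lipschitz with $f(0)=0$. Mollify $f|_{P_jX}$ at scale $1/j$, compose with $P_j$, and subtract the value at $0$. This gives $C^1$ maps $f_j$ with
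$$f_j(0)=0,\qquad \operatorname{Lip}f_j\le b\operatorname{Lip}f,\qquad f_j\to f\ \text{ pointwise}. \tag{2}$$
These properties persist if each $f_j$ is replaced by a convex combination of $f_j,f_{j+1},\dots$. For $X=\ell_1$ we use the coordinate projections. Then $b=1$, and each $f_j$ depends on finitely many coordinates.

## 3. Control measures

We treat two settings at once.

* **(a)** $X$ is any Banach space, $\mathcal G=\mathrm{Lip}_0(X)$, and $m_kg=\operatorname{lip}g$ for all $k\in\mathbb N$.
* **(b)** $X=\ell_1$, $\mathcal G$ consists of the $C^1$ functions in $\mathrm{Lip}_0(\ell_1)$ that depend on finitely many coordinates, and $m_kg=\max_{i\le k}|\partial_ig|$.

In both settings, $m_kg$ is upper semicontinuous, nondecreasing in $k$, and at most $\operatorname{Lip}g$.

**Theorem 1.** *In either setting, let $W\subset\mathcal F(X)$ be weakly precompact and let $0<\varepsilon<1$. There are $k\in\mathbb N$ and a finite positive compactly supported Borel measure $\lambda$ on $X$ such that*
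$$|\langle g,\mu\rangle|\le\varepsilon\operatorname{Lip}g+\int m_kg\,d\lambda\qquad(g\in\mathcal G,\ \mu\in W). \tag{3}$$

*Proof.* Put $\eta=\varepsilon/8$, $t_n=2^{-n}\eta$ and $M=1+\sup_{\mu\in W}\|\mu\|$.

By (F2), there is a compact convex set $K\ni0$ such that every $\mu\in W$ is within $\eta$ of a finitely supported $\mu'\in\mathcal F(K)$. Write
$$\mu'=\sum_i a_i(\delta(x_i)-\delta(y_i)),\qquad x_i,y_i\in K,\qquad \sum_i|a_i|\|x_i-y_i\|\le M,$$
and put $\rho_\mu=\sum_i|a_i|\mathcal H_{[x_i,y_i]}$. This is a measure on $K$ of mass at most $M$. By (1),
$$|\langle h,\mu'\rangle|\le\int\operatorname{lip}h\,d\rho_\mu\qquad(h\in\mathrm{Lip}_0(X)). \tag{4}$$

*Step 1: a limit measure.* Suppose the theorem fails. Call $\mu\in W$ *bad for $(k,\lambda)$* if some $g\in\mathcal G$ with $\operatorname{Lip}g\le1$ satisfies
$$\langle g,\mu\rangle>\varepsilon+\int m_kg\,d\lambda.$$
We call such a $g$ a witness. It necessarily satisfies $\int m_kg\,d\lambda<M$.

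Let $\mathcal C(k,\lambda)$ be the weak$^*$ closure in $C(K)^*$ of the set of measures $\rho_\mu$ with $\mu$ bad for $(k,\lambda)$. These sets are nonempty and compact, and they decrease as $k$ and $\lambda$ increase. Hence they have a common element $\rho$, which is a positive measure on $K$.

*Step 2: making the witnesses small.* For each $\tau>0$ there is a pair $(k,\sigma)$ such that
$$g\in\mathcal G,\quad \operatorname{Lip}g\le1,\quad \int m_kg\,d\sigma\le M\quad\Longrightarrow\quad |g|\le\tau\ \text{ on }K. \tag{5}$$
Indeed, take a finite set $N$ with $K\subset N+\frac\tau2B_X$, and put $\sigma=\frac{2M}\tau\sum_{x\in N}\mathcal H_{[0,x]}$. In setting (b), choose $N$ and $k$ so that $N$ lies in the span of the first $k$ unit vectors. Then $|g|\le\tau/2$ on $N$, which gives (5). The implication remains true if $k$ is increased.

*Step 3: the induction.* We choose integers $k_1<k_2<\cdots$, elements $\mu_n\in W$, functions $g_n\in\mathcal G$, and Lipschitz functions $u_n:X\to[0,1]$. With $\theta_n=\prod_{j<n}(1-u_j)$, they will satisfy:

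* **(i)** $\operatorname{Lip}g_n\le1$, $g_n$ is bounded, and $\|g_n\|_\infty\operatorname{Lip}\theta_n\le t_n$;
* **(ii)** $\langle g_n,\mu_n'\rangle>\varepsilon-\eta$;
* **(iii)** $m_{k_n}g_n\le u_n$ and $\int u_n\,d\rho<t_n$;
* **(iv)** $\int u_j\,d\rho_{\mu_n}<t_j$ for $j<n$;
* **(v)** in setting (b), $g_1,\dots,g_{n-1}$ depend only on the first $k_n$ coordinates.

Suppose the choices have been made for all indices below $n$. Take $\tau>0$ with $2\tau\operatorname{Lip}\theta_n\le t_n$. Take $(k_n,\sigma)$ satisfying (5), with $k_n$ larger than the previous integers and large enough for (v). Put $\lambda=\sigma+(M/t_n)\rho$.

We have $\rho\in\mathcal C(k_n,\lambda)$ and $\int u_j\,d\rho<t_j$ for $j<n$. So some $\mu_n$ that is bad for $(k_n,\lambda)$ satisfies (iv). A witness $g$ for $\mu_n$ satisfies $|g|\le\tau$ on $K$ and $\int m_{k_n}g\,d\rho<t_n$.

Let $g_n=\chi\circ g$, where $\chi$ is $C^1$, $|\chi'|\le1$, $|\chi|\le2\tau$, and $\chi(s)=s$ for $|s|\le\tau$. Then $g_n\in\mathcal G$, $g_n=g$ on $K$, and $m_{k_n}g_n\le m_{k_n}g$. This gives (i) and (ii).

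Finally, an upper semicontinuous function $X\to[0,1]$ is the decreasing pointwise limit of Lipschitz functions $X\to[0,1]$. Applying this to $m_{k_n}g_n$ gives $u_n$ satisfying (iii).

*Step 4: gluing.* Put $h_n=\theta_ng_n$. We claim that every finite sum $h=\sum\pm h_n$ has $\operatorname{Lip}h\le3$.

Fix $x\in X$. Apply (1) and (i) to the functions $(\theta_n-\theta_n(x))g_n$. This yields
$$\operatorname{lip}h(x)\le\operatorname{lip}\Big(\sum\pm\theta_n(x)g_n\Big)(x)+\eta.$$
Also,
$$\sum_n\theta_nu_n=\sum_n(\theta_n-\theta_{n+1})\le1.$$
In setting (a), the claim now follows from (iii).

In setting (b), it suffices to show that $\sum_n\theta_n(x)|\partial_ig_n(x)|\le2$ for each $i$. The terms with $i\le k_n$ sum to at most $1$, by (iii). The terms with $i>k_{n+1}$ vanish, by (v). At most one term remains, and it is at most $1$. This proves the claim.

Thus $S\mu=(\langle h_n,\mu\rangle)_n$ defines a bounded operator $S:\mathcal F(X)\to\ell_1$. By Schur's theorem, $S(W)$ is relatively norm compact. Therefore $\langle h_n,\mu_n\rangle\to0$.

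On the other hand,
$$\operatorname{lip}(g_n-h_n)\le1-\theta_n+t_n\le\sum_{j<n}u_j+t_n.$$
By (4) and (iv), $|\langle g_n-h_n,\mu_n'\rangle|\le\eta+Mt_n$. Since $\operatorname{Lip}h_n\le2$, condition (ii) gives
$$\langle h_n,\mu_n\rangle\ge\varepsilon-4\eta-Mt_n\longrightarrow\varepsilon/2.$$
This is a contradiction. ∎

## 4. Proofs of Theorems B and C

### Proof of Theorem B

*Weak sequential completeness.* Every sequence in $\mathcal F(X)$ lies in the free space of a separable subspace, so we may assume that $X$ is separable.

If $X$ is reflexive, use setting (a) and let $Y$ be the space of $C^1$ functions in $\mathrm{Lip}_0(X)$. If $X=\ell_1$, use setting (b) and let $Y=\mathcal G$. Equip $Y$ with the Lipschitz norm. By (F3) or (2), respectively, the restriction map $R:\mathcal F(X)\to Y^*$ is an isomorphic embedding.

Let $W$ be the set of terms of a weakly Cauchy sequence, and let $0<\varepsilon<1$. Take $k$ and $\lambda$ from Theorem 1. In the two cases, define
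$$Jg=Dg\in L_2(\lambda;X^*)\qquad\text{or}\qquad Jg=(\partial_ig)_{i\le k}\in L_2(\lambda;\ell_\infty^k).$$
Then $J$ is a bounded operator from $Y$ into a reflexive space $H$. By (3), there is $C$ such that
$$|\langle g,\mu\rangle|\le\varepsilon\|g\|+C\|Jg\|\qquad(g\in Y,\ \mu\in W).$$
The Hahn–Banach theorem gives $R(W)\subset\varepsilon B_{Y^*}+CJ^*(B_{H^*})$, and $J^*(B_{H^*})$ is weakly compact. Since $\varepsilon$ is arbitrary, Grothendieck's criterion shows that $R(W)$ is relatively weakly compact. Hence so is $W$, and the sequence converges weakly.

*The Dunford–Pettis property.* Weakly compact operators factor through reflexive spaces. So let $T:\mathcal F(\ell_1)\to Z$ be an operator with $Z$ reflexive and $\|T\|\le1$, and let $(\mu_n)$ be weakly null. We must show that $\|T\mu_n\|\to0$.

Suppose not. After passing to a subsequence, there are $c>0$ and a weakly convergent sequence $(z_n^*)$ in $B_{Z^*}$ with $z_n^*(T\mu_n)\ge c$. Subtracting its limit, we obtain a weakly null sequence $(y_n^*)$ with
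$$\|y_n^*\|\le2,\qquad\liminf_n y_n^*(T\mu_n)\ge c.$$

Apply Theorem 1 in setting (b) to $W=\{\mu_n\}$, with $2\varepsilon<c$. Take $f_j$ as in (2) for $f=T\circ\delta$. The space $L_2(\lambda;Z)$ is reflexive. Passing to convex combinations by Mazur's lemma, we may therefore assume that $\partial_if_j\to A_i$ in its norm for every $i\le k$.

Apply (3) to $y_n^*\circ f_j$ and let $j\to\infty$. We get
$$|y_n^*(T\mu_n)|\le2\varepsilon+\sum_{i\le k}\int|y_n^*(A_i(x))|\,d\lambda(x).$$
The integrals tend to $0$ by dominated convergence. Thus $c\le2\varepsilon$, a contradiction. ∎

### Proof of Theorem C

We may assume $Z\neq\{0\}$. Take operators $U:Z\to\mathcal F(X)$ and $T:\mathcal F(X)\to Z$ with $TU=I$ and $\|T\|=1$. Let $f=T\circ\delta$, and let $(f_j)$ be any sequence of $C^1$ maps satisfying (2). For $z^*\in Z^*$, define
$$(J_jz^*)(x)=z^*\circ Df_j(x)\in X^*.$$
This is a continuous function of $x$, bounded by $b\|z^*\|$.

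Apply Theorem 1 in setting (a) to the weakly compact set $U(B_Z)$, with $\varepsilon=1/(2b)$. For $z\in B_Z$ we get
$$|z^*(\hat f_jUz)|\le\tfrac12\|z^*\|+\int\|J_jz^*\|\,d\lambda.$$
Let $j\to\infty$ and take the supremum over $z$. After normalizing $\lambda$ to be a probability measure, we obtain $c>0$ such that
$$c\|z^*\|\le\liminf_j\|J_jz^*\|_{L_1(\lambda;X^*)}\qquad(z^*\in Z^*). \tag{6}$$
Neither $c$ nor $\lambda$ depends on the sequence $(f_j)$. Fix one such sequence and a free ultrafilter $\mathcal U$ on $\mathbb N$.

*Part 1.* By (6), the formula $\lim_{\mathcal U}\|J_jz^*\|_{L_2(\lambda;X^*)}$ defines an equivalent norm on $Z^*$. The space $L_2(\lambda;X^*)$ has every type and cotype that $X^*$ has, and these inequalities pass to the limit.

*Part 2.* Define $Jz^*$ as the weak limit of $J_jz^*$ along $\mathcal U$ in the reflexive space
$$L_{p'}(\lambda;\ell_{p'})=\ell_{p'}(L_{p'}(\lambda)).$$
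Then $J$ is linear and $\|J\|\le b$. For fixed $z^*$, Mazur's lemma gives convex combinations of the tails of $(J_jz^*)$ that converge to $Jz^*$ in norm. Applying (6) to the corresponding combinations of the $f_j$ yields $\|Jz^*\|\ge c\|z^*\|$. Thus $J$ is an isomorphic embedding.

Let $A_i$ be the weak limit of $\partial_if_j$ along $\mathcal U$ in $L_{p'}(\lambda;Z)$. The $i$-th coordinate of $Jz^*$ is $z^*\circ A_i$.

Now let $(z_n^*)$ be normalized and weakly null. By dominated convergence, each coordinate of $Jz_n^*$ tends to $0$ in $L_{p'}(\lambda)$. By a gliding hump argument, a subsequence of $(Jz_n^*)$ is an arbitrarily small perturbation of a seminormalized sequence supported on disjoint blocks of coordinates. Such a subsequence is equivalent to the unit vector basis of $\ell_{p'}$. ∎

## 5. The free space over $L_1$

### Vector fields

Let $E$ be a finite-dimensional normed space with a Lebesgue measure. For $V\in L_1(E;E)$, define
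$$\langle g,\partial V\rangle=\int_E Dg(x)V(x)\,dx\qquad(g\in\mathrm{Lip}_0(E)).$$
Then $\|\partial V\|\le\|V\|_1$. If $V$ is smooth and compactly supported, then $\partial V=-\int\operatorname{div}V(x)\,\delta(x)\,dx$. By density, $\partial V\in\mathcal F(E)$ for every $V$.

If $f$ is a Lipschitz map from $E$ to a finite-dimensional space and $f(0)=0$, then
$$\hat f(\partial V)=\int_E Df(x)V(x)\,dx. \tag{7}$$

**Lemma 2.** *Let $E'=E\oplus N$ be finite-dimensional, with the product Lebesgue measure. Let $U_t$ be the open ball of radius $t$ about $0$ in $N$. For $V\in L_1(E;E)$, put $V^t(x+y)=V(x)\mathbf 1_{U_t}(y)/|U_t|$. Then $\partial V^t\to\partial V$ in $\mathcal F(E')$ as $t\to0$.*

*Proof.* Since $\|V^t\|_1=\|V\|_1$, we may assume that $V$ is smooth and compactly supported. Integration by parts in $x$ then gives $\|\partial V^t-\partial V\|\le t\|\operatorname{div}V\|_1$. ∎

**Lemma 3.** *Let $u\in L_1(E)$, $0\ne\xi\in E^*$ and $v\in\ker\xi$. Let $\varphi:\mathbb R\to\mathbb R$ be bounded, measurable and periodic, with mean zero. Then $\|\partial(\varphi(\xi/t)\,u\,v)\|\to0$ as $t\to0$.*

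*Proof.* By density, we may assume that $u$ is smooth and compactly supported. Since $\xi$ is constant on lines parallel to $v$,
$$\langle g,\partial(\varphi(\xi/t)uv)\rangle=-\int g\,(\partial_vu)\,\varphi(\xi/t)\,dx.$$
The functions $\varphi(\xi/t)$ are uniformly bounded and tend to $0$ weak$^*$ in $L_\infty(E)$. By the Arzelà–Ascoli theorem, the functions $g\,\partial_vu$ with $g\in B_{\mathrm{Lip}_0(E)}$ form a relatively compact subset of $L_1(E)$. Hence the convergence is uniform in $g$. ∎

### The construction

**Proposition 4.** *Every Banach space $Z$ with a basis is isomorphic to a complemented subspace of $\mathcal F(L_1)$.*

*Proof.* Renorm $Z$ so that it has a normalized monotone basis $(e_n)$. Put $Z_n=\operatorname{span}\{e_1,\dots,e_n\}$, $Z_0=G_0=\{0\}$, and
$$G_n=\Big\{z=\sum_{i\le n}z_ie_i:\ \|z\|\le1,\ z_i\in2^{-i-1}\mathbb Z\Big\}.$$
These sets are finite and increasing. Rounding each coordinate up or down changes a vector by at most $1/2$, so
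$$\tfrac12B_{Z_n}\subset\operatorname{conv}G_n. \tag{8}$$

We work in $L_1=L_1(0,\infty)$. A *step space* is the span of finitely many functions $\mathbf 1_I/|I|$, where the $I$ are disjoint bounded intervals. We call these functions its *atoms*. The norm of an operator on a step space is the largest norm of the image of an atom. Averaging over the intervals, and discarding their complement, defines a norm-one projection of $L_1$ onto the step space.

Fix $\varepsilon=1/100$. We construct increasing step spaces $E_n$, with averaging projections $P_n$ satisfying $P_nP_{n+1}=P_n$, together with the following data.

* **(A)** A map $f_n:E_n\to Z_n$ with $f_n(0)=0$ and $\operatorname{Lip}f_n<4$. For $n\ge1$, we require $\|f_n-f_{n-1}\circ P_{n-1}\|\le2^{-n}$ on $E_n$.
* **(B)** Finitely many disjoint bounded open subsets of $E_n$, called *cells*, on each of which $f_n$ is affine, and a probability density $w_n$ vanishing outside the cells.
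* **(C)** For each $z\in G_n$, a vector field $V_z^n$ on the union of the cells. On each cell it is constant, equals an atom, and satisfies $Df_n\,V_z^n=z$.
* **(D)** An element $\mu_n\in\mathcal F(E_n)$ such that
$$\Big\|\partial(w_nV_z^n)-\mu_0-\sum_{i=1}^n z_i\mu_i\Big\|<\varepsilon\qquad(z\in G_n).$$

To start, let $E_0$ have one atom and let $f_0=0$. Take one bounded open interval as the cell, with uniform density $w_0$. Let $V_0^0$ be the atom, and put $\mu_0=\partial(w_0V_0^0)$.

Suppose stage $n$ is complete. Put $A=2^{-n-2}\mathbb Z\cap[-2,2]$ and $r=|A|$, and fix a bijection $\alpha:\mathbb Z/r\mathbb Z\to A$. By monotonicity of the basis, every element of $G_{n+1}$ has the form $z+ae_{n+1}$ with $z\in G_n$ and $a\in A$.

Below, $\approx$ denotes a norm error that the current choice can make arbitrarily small, simultaneously for the finitely many $z\in G_n$ and $a\in A$.

*Step 1: split the atoms.* Divide the interval of each atom $\omega$ of $E_n$ into $r$ equal parts. This gives atoms $\omega_j$, $j\in\mathbb Z/r\mathbb Z$. Add one more atom $\kappa$, supported on a new interval, and let $E_{n+1}$ be the resulting step space. Then
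$$\omega=\frac1r\sum_j\omega_j,\qquad P_n\omega_j=\omega,\qquad P_n\kappa=0.$$
Let $\kappa^*\in E_{n+1}^*$ be the coordinate functional of $\kappa$.

Write $E_{n+1}=E_n\oplus N$, where $N=E_{n+1}\cap\ker P_n$. For a small open ball $U$ about $0$ in $N$, replace each cell $C$ by $C+U$, and put
$$w(x+y)=w_n(x)\mathbf 1_U(y)/|U|,\qquad V_z=V_z^n\circ P_n.$$
By Lemma 2, we can choose $U$ so that $\partial(wV_z)\approx\partial(w_nV_z^n)$.

*Step 2: rotate the labels.* For $t>0$, cut the sets $C+U$ into the finitely many nonempty *layers*
$$Q=(C+U)\cap\{kt<\kappa^*<(k+1)t\},\qquad k\in\mathbb Z.$$
On this layer, give the atom $\omega_j$ the label $\alpha(j+k)$. If $V_z=\omega$ on $C+U$, define $W_{z,a}$ on $Q$ to be the atom $\omega_j$ with label $a$.

Almost everywhere on $C+U$,
$$W_{z,a}-V_z=\sum_j\varphi_j(\kappa^*/t)\,\omega_j,\qquad 
\varphi_j(s)=\mathbf 1_{\{\alpha(j+\lfloor s\rfloor)=a\}}-\frac1r.$$
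Each $\varphi_j$ is periodic with mean zero, and $\kappa^*(\omega_j)=0$. By Lemma 3, we can fix $t$ so that
$$\partial(wW_{z,a})\approx\partial(wV_z). \tag{9}$$

For a layer $Q\subset C+U$, define $\xi_Q\in E_{n+1}^*$ by $\xi_Q(\kappa)=0$ and
$$\xi_Q(\omega_j)=\begin{cases}\text{the label of }\omega_j\text{ on }Q,&\text{if }\|(Df_n|_C)\,\omega\|\le1,\\0,&\text{otherwise.}\end{cases}$$
Since $\|z\|\le1$ for $z\in G_n$, condition (C) gives
$$\xi_Q(W_{z,a})=a\quad\text{on }Q. \tag{10}$$
In particular, $\xi_Q(W_{0,1})=1$, so $\xi_Q\ne0$.

*Step 3: add a sawtooth.* Choose open sets $Q_0$ with compact closure in $Q$, so that their union carries $w$-mass as close to $1$ as we wish. Choose smooth functions $\chi_Q:E_{n+1}\to[0,1]$, compactly supported in $Q$ and equal to $1$ on $Q_0$.

Let $\psi(s)=\operatorname{dist}(s,2\mathbb Z)$. For small $\tau>0$, put
$$g=\sum_Q\tau\,\chi_Q\,\psi(\xi_Q/\tau),\qquad f_{n+1}=f_n\circ P_n+(g-g(0))e_{n+1}.$$
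On $Q$, write $\sigma=\psi'(\xi_Q/\tau)$, which equals $\pm1$ almost everywhere. Then $Dg=\chi_Q\sigma\xi_Q+O(\tau)$ almost everywhere on $Q$, and $Dg=0$ outside the layers.

Let $\beta$ be an atom of $E_{n+1}$. On $Q$, either $\xi_Q(\beta)=0$, or both $\|D(f_n\circ P_n)\beta\|\le1$ and $|\xi_Q(\beta)|\le2$. Consequently,
$$\operatorname{Lip}f_{n+1}\le\max\{\operatorname{Lip}f_n,3\}+O(\tau).$$
Since $0\le g\le\tau$, condition (A) holds for small $\tau$.

The new cells are the nonempty sets $Q_0\cap\{l\tau<\xi_Q<(l+1)\tau\}$, $l\in\mathbb Z$. On each of them, $f_{n+1}$ is affine and $\sigma$ is constant. Let $w_{n+1}$ be the normalized restriction of $w$ to their union. This gives (B). The choice of the sets $Q_0$ makes $\|w_{n+1}-w\|_1$ as small as we wish, independently of $\tau$.

For $z+ae_{n+1}\in G_{n+1}$, define
$$V^{n+1}_{z+ae_{n+1}}=W_{z,\sigma a}.$$
By (10), on the new cells,
$$Df_{n+1}\,W_{z,\sigma a}=z+\sigma\,\xi_Q(W_{z,\sigma a})\,e_{n+1}=z+ae_{n+1}.$$
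This is (C).

*Step 4: check linearity.* Put $\mu_{n+1}=\partial(w\sigma W_{0,1})$. We have
$$W_{z,\sigma a}=\tfrac12(W_{z,a}+W_{z,-a})+a\sigma W_{0,1}+\sigma v_{z,a},$$
where
$$v_{z,a}=\tfrac12(W_{z,a}-W_{z,-a})-aW_{0,1}.$$
On each layer $Q$, the vector $v_{z,a}$ is constant, does not depend on $\tau$, and belongs to $\ker\xi_Q$ by (10). Lemma 3 gives $\partial(w\sigma v_{z,a})\to0$ as $\tau\to0$. Together with (9) and Step 1, this yields, for small $\tau$,
$$\partial\big(w_{n+1}V^{n+1}_{z+ae_{n+1}}\big)\approx\partial(wW_{z,\sigma a})\approx\partial(w_nV_z^n)+a\mu_{n+1}.$$
The finitely many inequalities in (D) at stage $n$ are strict. Choosing $U$, $t$, the sets $Q_0$ and $\tau$, in that order, therefore gives (D) at stage $n+1$. This completes the induction.

*Conclusion.* Define $Te_i=\mu_i$ for $i\ge1$. We have $\|\partial(w_nV_z^n)\|\le1$ and $\|\mu_0\|\le1$, so (D) gives $\|Tz\|\le3$ for $z\in G_n$. By (8), $T$ extends to a bounded operator $Z\to\mathcal F(L_1)$.

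By (A), the maps $F_n=f_n\circ P_n$ converge uniformly to a $4$-Lipschitz map $f:L_1\to Z$. By (7) and (C), $\hat F_n(\partial(w_nV_z^n))=z$. Hence (D) gives
$$\|\hat F_n(\mu_0+Tz)-z\|\le4\varepsilon\qquad(z\in G_k,\ n\ge k).$$
Let $n\to\infty$ and compare with the case $z=0$. We obtain $\|\hat fTz-z\|\le8\varepsilon$ for all $z\in\bigcup_kG_k$.

By (8), $\|\hat fT-I\|\le16\varepsilon<1$. Thus $\hat fT$ is invertible, and $T$ is an isomorphism onto a complemented subspace. ∎

### Proof of Theorem D

By Proposition 4, $\mathbb P$ is isomorphic to a complemented subspace of $\mathcal F(L_1)$. By (F1), the separable space $\mathcal F(L_1)$ has the BAP, so it is isomorphic to a complemented subspace of $\mathbb P$. By (F4), Pełczyński's decomposition method applies and gives $\mathcal F(L_1)\simeq\mathbb P$. ∎

## 6. Proof of Theorem A

Consider the following isomorphic invariant of $\mathcal F(X)$:
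$$I(X)=\{q\in(1,\infty):\ \ell_q\text{ is isomorphic to a complemented subspace of }\mathcal F(X)\}.$$

We use three standard facts. The best type of $\ell_{q'}$ is $\min(q',2)$, and its best cotype is $\max(q',2)$. For $1<p<\infty$, both $\ell_p$ and $\ell_2$ are complemented in $L_p$. A space with the Dunford–Pettis property has no infinite-dimensional reflexive complemented subspace.

For $1<p<\infty$, we obtain:

| $X$ | $I(X)$ | Reason |
|---|---|---|
| $\ell_1$ | $\varnothing$ | Theorem B |
| $\ell_p$ | $\{p\}$ | (F1) and Theorem C(2) |
| $L_p$ | has minimum $\min(2,p)$ and maximum $\max(2,p)$ | (F1) and Theorem C(1) |
| $L_1$ | $(1,\infty)$ | Theorem D |
| $c_0$ | contained in $[2,\infty)$ | Theorem C(1), since $\ell_1$ has cotype 2 |

The first four rows distinguish all the spaces $\mathcal F(\ell_p)$ and $\mathcal F(L_p)$, $1\le p<\infty$, apart from the isometric pair $\mathcal F(\ell_2)$ and $\mathcal F(L_2)$.

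The last two rows give $\mathcal F(c_0)\not\simeq\mathcal F(L_1)$. Finally, $\mathcal F(c_0)$ contains $c_0$ by (F1), while all the remaining free spaces are weakly sequentially complete by Theorem B. ∎
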